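\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\ep{\varepsilon}
\newcommand\om{\omega}
\newcommand\la{\lambda}
\newcommand\vp{\varphi}
\newcommand\vt{\vartheta}
\newcommand\pa{\partial}
\newcommand\bbR{\mathbb R}
\newcommand\mA{\mathcal A}
\newcommand\mB{\mathcal B}
\newcommand\mD{\mathcal D}
\newcommand\mL{\mathcal L}
\newcommand\mN{\mathcal N}
\newcommand\mO{\mathcal O}
\newcommand\mR{\mathcal R}
\newcommand\mX{\mathcal X}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\title{The Hydrodynamic Limit of the Boltzmann Equation\\ Is Not Determined by Finitely Many Moments}
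\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper shows that no moment model, whatever its order of accuracy in the Knudsen number $\mathit{Kn}$, predicts all near-equilibrium flows of a hard-sphere gas in the continuum limit. We construct two sequences of nonnegative strong solutions of the Boltzmann equation, without forces or boundaries. Their initial data differ by less than every power of $\mathit{Kn}$, and they have exactly the same moments up to an order that tends to infinity. As $\mathit{Kn}\to0$, they converge uniformly to two different continuous solutions of the compressible Euler equations. Consequently, every moment model makes an error of order one on one of the two sequences. The proof uses a chain of acoustic parametric amplifiers, which carries a purely kinetic perturbation to the macroscopic scale in finite time.
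\end{abstract}

\section{Introduction}

The Boltzmann equation describes a dilute gas by a function of position and velocity. When the Knudsen number is small, one expects a few fields to carry all the relevant information. The Chapman--Enskog expansion uses five fields, but its higher truncations can be ill-posed \cite{Bobylev}. The moment method \cite{Grad49,Levermore,ST} uses more fields and fewer derivatives. Recently, Cai, Li, Lu and Wang \cite{CLLW} constructed, for general collision operators, finite moment systems of arbitrarily high formal order of accuracy.

All these models rest on one premise: as $\mathit{Kn}\to0$, finitely many moments of the initial distribution determine the later macroscopic flow. Hydrodynamic limit theorems support the premise for smooth flows \cite{Nishida,Caflisch,GJJ} and for several classes of flows with shocks \cite{Yu,CKK}. Rough entropy solutions of the Euler equations need not be unique \cite{CDK}, but such results do not say what the Boltzmann equation selects. On physical grounds, Lorenz \cite{Lorenz} and Ruelle \cite{Ruelle} argued that in a flow with many scales a microscopic disturbance can become macroscopic in finite time.

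This work disproves the premise for hard spheres. The flows are planar, uniformly close to equilibrium, and free of shocks and vacuum. Their gradients grow more slowly than every power of $1/\mathit{Kn}$. Yet their limit is changed by a perturbation that is smaller than every power of $\mathit{Kn}$ and lies in a spherical harmonic of arbitrarily high degree. To our knowledge, no example of this kind was known. It differs from the non-uniqueness of renormalized solutions at fixed Knudsen number \cite{OpenAI}, since our solutions are strong and have distinct data.

The construction draws on several earlier ideas. Chains in which each instability seeds a larger and slower one have recently given non-uniqueness for the incompressible Euler equations in the plane \cite{Choi,HQSZ,Coiculescu}. Resonance as a source of non-uniqueness appears in \cite{CJS}, and the resonant interaction of sound with entropy waves in \cite{MR,JMR}. Solving the Euler equations as an evolution in the material variable is the method of Temple and Young \cite{TY}. Our resonators are of von Neumann--Wigner type \cite{vNW} and are analyzed in Pr\"ufer variables as in \cite{KLS}. The kinetic part uses Grad's initial layer \cite{Grad63}, two Maxwellian weights \cite{Caflisch,LYY}, and Alinhac's good unknown \cite{Alinhac}.

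The paper is arranged as follows. Section~\ref{sec:bg} collects background material. Section~\ref{sec:main} states the main results, and Section~\ref{sec:app} applies them to moment models. The proofs occupy Section~\ref{sec:proofs}, and Section~\ref{sec:concl} concludes.

\section{The Boltzmann equation and the Euler equations}\label{sec:bg}

\subsection{Boltzmann equation}
We write $\ep=\mathit{Kn}$ and consider
\begin{equation}\label{eq:B}
\mD f:=\pa_tf+v_1\pa_xf=\ep^{-1}Q[f,f],\qquad x\in\bbR,\ v\in\bbR^3,
\end{equation}
where $Q$ is the symmetrized hard-sphere collision operator. Let $M_U$ be the Maxwellian with parameters $U=(\rho,u,\theta)$, the velocity $u$ pointing along the $x$-axis. Put $U_*=(\frac35,0,\frac53)$ and $\mu=M_{U_*}$. For a Maxwellian $M$, let
\[
\mL_M=2Q[M,\cdot],\qquad |f|_M^2=\int f^2M^{-1}dv,\qquad |f|_{M,1}=|\langle v\rangle^{1/2}f|_M .
\]
A function is \emph{microscopic} if its mass, momentum and energy vanish. We use three standard facts, uniformly for $M$ near $\mu$.
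\begin{enumerate}[label=(K\arabic*)]
\item $\mL_M$ is self-adjoint with kernel $\operatorname{span}\{1,v,|v|^2\}M$, and $\langle\mL_Mf,f\rangle_M\le-c|f|_{M,1}^2$ for microscopic $f$.
\item $|\langle v\rangle^{-1/2}Q[f,g]|_M\le C(|f|_{M,1}|g|_M+|f|_M|g|_{M,1})$; see \cite{GPS}.
\item For $\frac12<\alpha<1$, the semigroup $e^{t\mL_M}$ decays exponentially on microscopic functions in the norm $\sup|f|M^{-\alpha}$. In particular $\mL_M^{-1}$ is bounded on them. This follows from (K1), Duhamel's formula and the weighted form of Grad's kernel estimate \cite[Lemma 3]{Guo}.
\end{enumerate}
Fix a Maxwellian $\mu_0$ that is close to $\mu$ but strictly colder, and put $\mX=H^1_x(L^2(\mu_0^{-1}dv))$. All local Maxwellians below are much closer to $\mu$ than $\mu_0$ is.

\subsection{Euler equations}
For a smooth planar flow let $p=\rho\theta$, write $1/\rho=\frac53Z^{-2}p^{-3/5}$, and label the particles by $y$, where $Z\,dy=\rho\,dx$. Conservation of entropy means $Z=Z(y)$, and $W=(p-1,u)$ solves
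\begin{equation}\label{eq:E}
\pa_tG(p)+Z\pa_yu=0,\qquad \pa_tu+Z^{-1}\pa_yp=0,\qquad G(p)=-\tfrac53p^{-3/5}.
\end{equation}
The state $U_*$ corresponds to $Z=1$, $W=0$. The linearized equation is
\begin{equation}\label{eq:lin}
\pa_t(SX)+\mA X=F,\qquad S=\operatorname{diag}(\gamma,1),\quad\gamma=G'(p),\quad \mA X=(Z\pa_yX_2,Z^{-1}\pa_yX_1).
\end{equation}
The operator $\mA$ is skew-adjoint for $\|X\|^2=\int(|X_1|^2/Z+Z|X_2|^2)\,dy$. We put $\|X\|_\gamma^2=\langle SX,X\rangle$. For $F=0$, the density $\mathsf e=\gamma X_1^2/Z+ZX_2^2$ satisfies
\begin{equation}\label{eq:en}
\pa_t\mathsf e+2\pa_y(X_1X_2)=-\gamma_tX_1^2/Z .
\end{equation}
The \emph{future} and the \emph{past} of a point are the cones bounded by the two characteristics through it. Energy can only enter a future and only leave a past. Energy estimates can therefore be localized by such cones.

With $q=Z'/(2Z)$, the Riemann invariants $R^\pm=5(p^{1/5}-1)Z^{-1/2}\pm Z^{1/2}u$ satisfy
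\begin{equation}\label{eq:R}
(\pa_y\pm\sqrt\gamma\,\pa_t)R^\pm=-qR^\mp .
\end{equation}
Where $Z=1$ and $F=0$, their linearizations $X^\pm=\sqrt\gamma X_1\pm X_2$ satisfy
\begin{equation}\label{eq:Rlin}
(\pa_y\pm\sqrt\gamma\,\pa_t)X^\pm=O(|\pa_tR^\pm|\,|X_1|).
\end{equation}

We shall also solve \eqref{eq:E} \emph{sideways}, from data on a line $y=y_0$. Changing these data for $t_1\le t\le t_2$ affects neither the past of $(t_1,y_0)$ nor the future of $(t_2,y_0)$. Let $|W|_{s,\om}=\sum_{i\le s}\om^{-i}\sup_t|\pa_t^iW|$. Suppose that $W$ solves \eqref{eq:E} and that $\widetilde W$ solves it with a residual $\varrho$. Suppose also that both are small and satisfy $\int\sup_t|\pa_tW|\,dy\le1$. Integration of \eqref{eq:R} along characteristics, with the usual tame commutator bound, gives
\begin{align}
|W(y)|_{s,\om}&\le C_se^{\int|q|}\,|W(y_0)|_{s,\om},\label{eq:S1}\\
\sup_t|W-\widetilde W|(y)&\le Ce^{\int|q|}\Big(\sup_t|W-\widetilde W|(y_0)+\int\sup_t|\varrho|\,dy\Big).\label{eq:S2}
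\end{align}
The integrals are taken between $y_0$ and $y$. The solution continues as long as it is small and bounded in $C^1$.

\subsection{Orders of magnitude}
The construction has stages $n=n_0,\dots,J$, where $n_0$ is large and fixed and $J\to\infty$. Stage $n$ has frequency, growth rate, gain exponent and position
\[
\om_n=\exp(1000^n),\qquad\la_n=\exp(n^2),\qquad L_n=\lceil\exp(n^{3/2})\rceil,\qquad y_n=2^{-n}.
\]
We use the relations $\om_{n+1}=\om_n^{1000}$ and
\[
\la_n=\om_n^{o(1)},\quad\la_{n+1}=\la_n^{1+o(1)},\quad 2^nL_{n+1}=\la_n^{o(1)},\quad n^CL_n=o(L_{n+1}),\quad n\log\om_{n+1}=o(L_n).
\]
Bounds for stage $n$ are uniform in $J$. We denote by $\mO$ the class of families of smooth functions of $(t,x)$, indexed by $J$ and supported in a fixed bounded $x$-interval, such that the function and each of its derivatives are bounded by $e^{o(L_J)}$. For a weight $d(t)$, the class $d\mO$ is defined by the bound $d(t)e^{o(L_J)}$.

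\section{Main results}\label{sec:main}

\subsection{Two hydrodynamic limits from the same moments}
Let $P_l$ be the Legendre polynomial of degree $l$.

\begin{theorem}\label{thm:main}
For every $\delta>0$ there are continuous, entropy-conserving weak solutions $U_\pm$ of the Euler equations on $[0,3]\times\bbR$, with $|U_\pm-U_*|\le\delta$ and $U_\pm-U_*$ compactly supported, such that
\[
U_+(t)=U_-(t)\quad\text{for }t\le1,\qquad U_+(3)\ne U_-(3).
\]
There are also $\ep_j\to0$ and nonnegative solutions $f^j_\pm\in\mu+C([0,3];\mX)$ of \eqref{eq:B} with $\ep=\ep_j$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\sup_{t,x}|f^j_\pm-M_{U_\pm}|_{\mu_0}\to0$.
\item $\sup_{t\le1}\|f^j_+-f^j_-\|_{\mX}=O(\ep_j^N)$ for every $N$.
\item $(f^j_+-f^j_-)(0)=H_j(x)\psi_j(|v|)P_{l_j}(v_1/|v|)$, where $l_j\to\infty$ and $H_j,\psi_j$ are smooth with compact support. On the support of $H_j$ one has $f_-^j(0)=\mu$.
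\item $\sup_t\|f^j_\pm-M_{U^j_\pm}\|_{\mX}\le\ep_j^{1-o(1)}$ for smooth Euler solutions $U^j_\pm$, each derivative of which is bounded by $\ep_j^{-o(1)}$.
\end{enumerate}
\end{theorem}

\begin{remark}
By (iv), the solutions stay in the continuum regime. The theorem does not contradict the formal results of \cite{CLLW} or the limit theorems for smooth flows. The initial data depend on $\ep_j$, and their common limit has a temperature that is continuous but of infinite variation.
\end{remark}

\subsection{The underlying Euler flows}
The fluid part of the proof is the following statement.

\begin{theorem}\label{thm:euler}
Let $\delta>0$ and $k\ge2$. For all large $J$ there are smooth Euler solutions $U^J_-$ on $[-1,5]$ and $U^J_+$ on $[0,3]$, a compact interval $K$, a set $\mathcal Z\supset[0,1/\la_J]\times K$, and a nondecreasing weight $d\le1$ with $d=e^{-L_J}$ on $[0,1]$, such that:
\begin{enumerate}[label=(E\arabic*)]
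\item $|U^J_\pm-U_*|\le\delta$, $U^J_\pm-U_*\in\mO$, and $\int_0^3\|\pa_x(p,u)\|_\infty dt\le CL_J$ with an absolute constant $C$. The solutions are equicontinuous, uniformly in $J$ and $k$. In every uniform limit of such pairs, the two members differ at $t=3$.
\item $U^J_+-U^J_-\in d\mO$, and this difference tends to zero uniformly on $\{d<1\}$. At $t=0$ it equals $(0,H^{(k)},0)$, where $H\in e^{-L_J}\mO$ is supported in $K$. On $\mathcal Z$ one has $U^J_-=U_*$.
\item Consider the linearized Euler equations with sources of momentum and energy. About $U^J_-$, each source in $\mO$ that is given near $[0,3]$ and vanishes on $\mathcal Z$ admits some solution with the same properties. About $U^J_+$, the solution with source and initial data in $d\mO$ belongs to $d\mO$.
\end{enumerate}
\end{theorem}

The mechanism is as follows. Near $y_n$, a weak entropy grating traps sound of frequencies $\om_n$ and $2\om_n$. A pump wave of frequency $2\om_n$ fills this cavity for a time $L_n/\la_n$ and amplifies the lower mode by about $e^{L_n}$. Outside the cavity the pump is too weak to form a shock. A much weaker probe wave then converts part of the output to the frequency $\om_{n-1}$ of the next cavity. The whole relay takes finite time, because $\sum(L_n/\la_n+2^{-n})<\infty$.

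\section{Applications to moment models}\label{sec:app}

\begin{definition}
A \emph{moment model} consists of a finite-dimensional, rotation-invariant space $\mathbb V$ of test functions containing $1,v,|v|^2$, together with a rule. The space may depend on $\rho$ and $\theta$. The rule predicts the densities of mass, momentum and energy at later times from $\ep$ and the initial fields $U(0,x)$ and $\int f(0,x,v)\phi(v-u)\,dv$, $\phi\in\mathbb V$.
\end{definition}

No locality, continuity or other structure is required of the rule. The definition covers every Chapman--Enskog truncation, the systems of \cite{Grad49,Levermore,ST}, and the hyperbolic and regularized models of \cite{CLLW} of every order.

\begin{corollary}\label{cor:no}
There are $c>0$ and a spatial average of a conserved density against a fixed smooth test function with the following property. For every moment model and all large $j$, the predicted value of this average at $t=3$ is wrong by at least $c$ for one of the two data $f^j_\pm(0)$.
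\end{corollary}
\begin{proof}
A finite-dimensional representation of the rotation group contains spherical harmonics of bounded degree only. By (iii), the model therefore receives the same input from both data when $j$ is large. By (i), some fixed average has two different limits at $t=3$.
\end{proof}

\begin{corollary}
There are nonnegative functions $g^j$ with $g^j(0)=f^j_-(0)$ that solve \eqref{eq:B} up to a residual of size $O(\ep_j^N)$ in $\langle v\rangle\mX$ for every $N$, and whose limit differs from that of $f^j_-$.
\end{corollary}
\begin{proof}
Take $g^j=f^j_-+\chi(t)(f^j_+-f^j_-)$, where $\chi$ increases smoothly from $\chi(0)=0$ to $\chi=1$ on $[1,3]$. Then use (i) and (ii).
\end{proof}

Thus consistency to all orders in the Knudsen number does not imply convergence.

\section{Proofs of theorems}\label{sec:proofs}

\subsection{Some lemmas}

\subsubsection{The cavity}
Solutions of $\mA e=-i\xi e$, $\xi\in\bbR$, are spanned by functions $e=A(Z^{1/2}\cos\vt,-iZ^{-1/2}\sin\vt)$ with
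\[
\vt'=\xi+q\sin2\vt,\qquad(\log A)'=-q\cos2\vt .
\]
Let $h$ be large, and let $\chi_0$ be a smooth step that vanishes near $0$ and equals $1$ on $[1,\infty)$. For $y\ge0$, solve these equations simultaneously for $\xi=1,2$, with $\vt_\xi(0)=0$, $A_\xi(0)=1$ and
\[
q=\chi_0(y)\,\frac{100\cos2\vt_1+4\cos2\vt_2}{y+h}.
\]
Put $Z(y)=\exp(-2\int_{|y|}^\infty q)$. We call a vector function \emph{even} if its first component is even and its second is odd. We obtain even solutions $e_1,e_2$ on $\bbR$, whose first components we denote by $p_1,p_2$.

\begin{lemma}\label{lem:cav}
One has $Z=1+O(1/(|y|+h))$, $A_1\asymp(1+y/h)^{-50}$ and $A_2\asymp(1+y/h)^{-2}$. The only eigenvalues of $\mA$ are $\pm i$ and $\pm2i$, and they are simple. A multiple $\pi$ of $p_2$, bounded uniformly in $h$, satisfies $\int\pi p_1^2/Z=-2\|e_1\|^2$. Moreover $\int_0^Y|q|\le78\log Y+C$. The transfer matrix between two points of $[0,Y]$ is bounded by $CY^{50}$ for all real $\xi$, and by $C$ for $|\xi|\ge3$.
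\end{lemma}
\begin{proof}
If $\vt'=\zeta+O(1/(y+h))$ with $\zeta\ne0$, integration by parts gives
\[
\Big|\int_{y'}^{y''}\frac{e^{i\vt}}{y+h}\,dy\Big|\le\frac C{|\zeta|(y'+h)} .
\]
This yields the bound on $Z$, the relation $\vt_\xi=\xi y+O(1/h)$ for $\xi=1,2$, and the formulas for $A_1,A_2$ up to factors $1+O(1/h)$. Since $\cos2y\cos^2y$ has mean $\frac14$, the quotient $\|e_1\|^{-2}\int p_2p_1^2/Z$ tends to $99/404$ as $h\to\infty$.

For $|\xi|\ne1,2$, the same estimate shows that $\log A$ is bounded, so there is no eigenfunction. The bound is uniform away from $|\xi|=1,2$. Simplicity follows from the constancy of the Wronskian. If $|\xi|$ is near $j\in\{1,2\}$, we bound the resonant term by
$|\cos2\vt_j\cos2\vt|\le\frac12+\frac14\cos4\vt_j+\frac14\cos4\vt$.
Finally, $|\cos2\vt_j|\le\frac34+\frac14\cos4\vt_j$ gives the bound on $\int|q|$.
\end{proof}

For stage $n$ we drop the index and put $Y=(L^2\om/\la)^{1/100}$. We cut off $q$ smoothly on $[Y,2Y]$ and recompute $Z$ and the stationary solutions. This changes $Z$ by $O(1/Y)$ and the transfer matrices by bounded factors. We then replace the variable by $\om(y-y_n)$. The resulting \emph{grating} occupies $I_n=\{|y-y_n|\le2Y/\om\}$. The medium $Z$ consists of the gratings $n_0,\dots,J$ and equals $1$ elsewhere.

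Let $e$ be the stationary solution of frequency $\om$ obtained in this way, multiplied by $\om^{1/2}/\|e_1\|$. Next to $I_n$ it has size $O(\om^{1/2}Y^{-50})=O(\la^{1/2}/L)$. Let $\vp$ be $e$ times an even cutoff of scale $1/\la$ supported in $B=\{|y-y_n|\le2/\la\}$. Then
\begin{equation}\label{eq:quasi}
\|\vp\|=1+o(1),\qquad\|(\mA+i\om)\vp\|\le C\la/L,\qquad\|\vp\|_{\bbR\setminus I_n}\le C/L .
\end{equation}
Let $\tilde\vp$ be the normalized mode of frequency $2\om$, cut off smoothly within $I_n$, so that $\|(\mA+2i\om)\tilde\vp\|=o(\om)$. The \emph{amplitudes} of a real function $X$ are
\[
z=z_n[X]=\sqrt2\,\langle SX,e^{i\om t}\vp\rangle,\qquad\tilde z=\sqrt2\,\langle SX,e^{2i\om t}\tilde\vp\rangle .
\]

For an envelope $m(t)$, let $w[m]$ be the sideways solution of $\pa_tw+\mA w=0$ with data $\Re(me^{i\om t})e(y_n)$ on $y=y_n$. Apply the Fourier transform in $t$ and variation of constants. Lemma~\ref{lem:cav} and the integrability of $A_1$ give, on $I_n$,
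\begin{equation}\label{eq:probe}
w[m]=\Re\big(e^{i\om t}(m(t)e(y)+m_1(t,y))\big),\qquad|\hat m_1(\xi,y)|\le CL\la^{-1/2}|\xi\hat m(\xi)|.
\end{equation}

\subsubsection{Amplification}
\begin{lemma}\label{lem:amp}
Fix $h$. Let $\mathcal T$ be a time interval of length $1/\la$. Suppose that on $\mathcal T\times B$
\[
\gamma=1+\frac\la\om\chi(t)\,\pi(\om(y-y_n))\sin2\om t+\gamma^r,\qquad\om|\gamma^r|+|\nabla\gamma^r|\le1,
\]
where $0\le\chi\le1$ and $|\chi'|\le C\la$, and that $|\gamma_t|\le1$ outside $B$. Then, as $n\to\infty$, solutions of \eqref{eq:lin} satisfy
\begin{equation}\label{eq:loc}
\int_{\mathcal T}\!\int_B|\gamma_t||X|^2\le C\sup_{\mathcal T}(|z|^2+|\tilde z|^2)+o(1)\sup_{\mathcal T}\big(\|X\|_B+\la^{-1}\|F\|_B\big)^2 .
\end{equation}
If $F=0$, put $r^2=(\|X\|_\gamma^2-|z|^2)_+$ and $\zeta=(\Re z,\Im z,r)$. Then $|\zeta|=(1+o(1))\|X\|_\gamma$, and for $t,t'\in\mathcal T$,
\begin{equation}\label{eq:step}
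\zeta(t')=\operatorname{diag}(e^s,e^{-s},1)\,\zeta(t)+o(1)|\zeta(t)|,\qquad s=\la\int_t^{t'}\chi .
\end{equation}
\end{lemma}
\begin{proof}
Rescale so that $\om=1$ and $y_n=0$, and put $\nu=\la/\om$. Normalize the last supremum in \eqref{eq:loc} to be at most $1$. Let $X^\perp=X-\sqrt2\Re(ze^{it}\vp+\tilde ze^{2it}\tilde\vp)$. We claim that for each fixed $\Lambda$, the mean of $\|X^\perp\|^2_{[-\Lambda,\Lambda]}$ over $\mathcal T$ is $o(1)$.

Consider a sequence of solutions, with $n\to\infty$, on a window $[0,T]$ of fixed length. Then $\gamma\to1$, $\nabla\gamma\to0$ and $F\to0$, and the medium converges locally to that of Lemma~\ref{lem:cav}. Suppose first that $X(0)\rightharpoonup0$. Then $X\rightharpoonup0$, and the div--curl lemma gives $ZX_2^2-\gamma X_1^2/Z\rightharpoonup0$. Besides \eqref{eq:en}, we have
\[
2\pa_t(\gamma X_1X_2)+\pa_y\mathsf e=2q(ZX_2^2-\gamma X_1^2/Z)+o(1).
\]
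Hence the weak limits of $\mathsf e\pm2X_1X_2$ are nonnegative measures transported with speeds $\pm1$. It follows that
\begin{equation}\label{eq:esc}
\limsup\int_0^T\|X\|^2_{[-\Lambda,\Lambda]}\,dt\le C\Lambda,\qquad\text{independently of }T.
\end{equation}

Applied to the limiting equation itself, \eqref{eq:esc} shows that $\Pi_T=T^{-1}\int_0^Te^{t\mA}1_{[-\Lambda,\Lambda]}e^{-t\mA}dt$ has essential norm at most $C\Lambda/T$. Let $P_c$ be the projection onto the continuous spectral subspace. The RAGE theorem \cite[Theorem 5.8]{CFKS} says that the time averages of $e^{t\mA}\mathsf KP_ce^{-t\mA}$ tend to zero in norm when $\mathsf K$ is compact. Averaging $\Pi_T$ in time therefore gives $\|P_c\Pi_{T'}P_c\|\to0$ as $T'\to\infty$.

In general $X(0)\rightharpoonup X_0$ along a subsequence. Then $X$ is the sum of a solution converging strongly to $e^{-t\mA}X_0$ and one to which \eqref{eq:esc} applies. Also $X-X^\perp$ converges to $(1-P_c)e^{-t\mA}X_0$. So the mean of $\|X^\perp\|_{[-\Lambda,\Lambda]}^2$ over any window of length $T$ is uniformly small, if first $T$ and then $n$ is large. This proves the claim. Since $\pi$ vanishes at infinity, \eqref{eq:loc} follows.

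Now let $F=0$ and $\|X(t)\|=1$. By \eqref{eq:quasi} and \eqref{eq:en},
\[
\dot z=-i\sqrt2e^{-it}\int(\gamma-1)\frac{X_1\vp_1}Z\,dy+o(\nu),\qquad\frac d{dt}\|X\|_\gamma^2=-\int\gamma_t\frac{X_1^2}Z\,dy .
\]
By the claim, we may replace $X$ by $X-X^\perp$ in the integrals, at a cost $o(1)$ over $\mathcal T$. Since $\dot z$ and $\dot{\tilde z}$ are $o(1)$, the terms with nonzero frequency also integrate to $o(1)$. The remaining terms are $\nu\chi\bar z$ and $2\nu\chi\Re z^2$. Thus $z$ follows the equation $\dot z=\nu\chi\bar z$, and $\|X\|_\gamma^2-|z|^2$ is conserved, both up to $o(1)$. Finally, $|z|\le(1+o(1))\|X\|_\gamma$ by Bessel's inequality.
\end{proof}

From now on $h=h_n$ tends to infinity so slowly that Lemma~\ref{lem:amp} remains valid and the constants depending on $h$ are at most $n$.

Let $b_n=a_n+L_n/\la_n$, and divide $[a_n,b_n]$ into $L_n$ equal steps. Let $\chi_n$ be a smooth cutoff supported in $[a_n,b_n]$. It equals $1$ except on the first and last steps, where its mean is $\frac12$. If the hypothesis of Lemma~\ref{lem:amp} holds on $[a,b]=[a_n,b_n]$ with $\chi=\chi_n$, iteration gives the following properties. In the first three, $F=0$.
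\begin{enumerate}[label=(P\arabic*)]
\item $\|X(t')\|\le Ce^{(1+o(1))\la|t'-t|}\|X(t)\|$.
\item The cone $|\Re z|\ge|(\Im z,r)|$ is preserved from step to step. Solutions starting in it satisfy $\|X(t')\|\ge ce^{(1-o(1))\la(t'-t)}\|X(t)\|$ for $t'\ge t$. The same holds backward in time, with $\Re z$ and $\Im z$ exchanged.
\item If $\Re z(b)=0$, then $\|X(t)\|\le e^{o(L)}\|X(a)\|$. Indeed, such a solution never enters the cone unless it vanishes.
\item By \eqref{eq:en} and \eqref{eq:loc}, on each step
\[
\|X(t+1/\la)\|_\gamma\le(1+o(1))\|X(t)\|_\gamma+C\sup\big(|z|+|\tilde z|+\la^{-1}\|F\|\big).
\]
This remains true if the source has an additional part $O((1+|\gamma_t|)|X|)$.
\end{enumerate}
By \eqref{eq:lin}, the amplitudes of $\pa_tX$ are at most $C(\om\|X\|_B+\|F\|_B)$. So (P4) bounds each time derivative in terms of lower ones, with no further exponential growth.

\subsubsection{The background flow}
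Let $a_{n_0}=2$, and suppose that the times satisfy
\begin{equation}\label{eq:time}
a_n-y_n-14/\la_n\le b_{n+1}-y_{n+1}\le a_n-y_n-8/\la_n .
\end{equation}
Then the windows $[a_n,b_n]$ are disjoint and close to $t=2$. The \emph{pump} $\mathsf P_n$ is $\chi_n(t)$ times the standing wave of frequency $2\om_n$ in grating $n$. It is normalized so that, up to the truncation of the grating, its pressure is $-\frac58\frac\la\om\chi_n\pi\sin2\om t$. The \emph{probe} is $\eta_nw[m_n]$. Here $0\le\eta_n\le\om_n^{-n}$, the envelope $m_n$ is supported in $b_n+[10,12]/\la_n$, and $|m_n^{(i)}|\le C_i\om_n^i$. We take $\eta_{n_0}=0$.

Start from $W^{n_0-1}=0$. Obtain $W^n$ from $W^{n-1}$ by adding the traces of the pump and the probe to the data on $y=y_n$ and solving sideways. Put $W=W^J$.

\begin{lemma}\label{lem:bg}
These solutions are smooth on $\bbR\times[-10,10]$, one has $|W|_{s,\om_J}\le C_s^J\om_J^3$, and
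\begin{equation}\label{eq:bg}
\big|\pa_t^i(W^n-W^{n-1}-\mathsf P_n1_{I_n})\big|\le\om_n^{i-1.01},\qquad0\le i\le3 .
\end{equation}
Moreover $W^n=0$ in the past of $(a_n,y_n)$, and $W=W^n$ in the future of $(b_{n+1}+12/\la_{n+1},y_{n+1})$.
\end{lemma}
\begin{proof}
The last assertions follow by induction from \eqref{eq:time} and sideways uniqueness. For $l\ge n$, let $W^{n,l}$ be the solution constructed with the gratings $n_0,\dots,l$ only. We argue by continuity under the hypotheses of \eqref{eq:S1} and \eqref{eq:S2}. The bounds we obtain improve these hypotheses, because $\sum\om_n^{-0.01}$ and $\sum\la_n|I_n|$ are small.

Over half of grating $n$ we have $e^{\int|q|}\le\om_n^{0.78+o(1)}$. Hence \eqref{eq:S1} gives $|W^{n,l}|_{s,\om_n}\le C_s^l\om_l^3$. By interpolation with $s=10^4$, each sup-norm bound below extends to the norm $|\cdot|_{3,\om_n}$ at the cost of a factor $\om_l^{0.002}$.

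\emph{Adding a pump.} On $I_n$, the functions $W^{n-1,n}$ and $\mathsf P_n$ have disjoint supports, and their sum has residual $O(\la^2/\om)$. By \eqref{eq:S2}, this sum differs from $W^{n,n}$ by at most $\om^{-1-0.99+0.78+o(1)}\le\om^{-1.2}$. At the ends of $I_n$, the pump has size $C\la\om^{-1}Y^{-2}=\om^{-1.02+o(1)}$. The coarser gratings multiply differences by at most $\om_{n-1}^2=\om_n^{0.002}$. Thus $|W^{n,n}-W^{n-1,n}|\le\om_n^{-1.017}$ outside $I_n$.

\emph{Adding a grating $l>n$.} The solution is unchanged to the right of $I_l$. On $I_l$, take the first Picard iterate of the sideways problem. Its residual is at most $\om_n^2|I_l|$. By \eqref{eq:S2}, its error is at most $\om_n^2|I_l|^2\om_l^{1.56+o(1)}$. The iterate itself varies by $O(|I_l|)$ across $I_l$. Hence $|W^{n,l}-W^{n,l-1}|\le\om_l^{-0.41}$. Interpolating and summing over $l$ gives \eqref{eq:bg}.
\end{proof}

By \eqref{eq:bg} and \eqref{eq:E}, $\nabla W$ is small outside the \emph{active boxes} $[a_n,b_n]\times I_n$. In box $n$ it is at most $C\la_n$, with $C$ independent of $h$. The coefficient $\gamma=G'(p)$ satisfies the hypothesis of Lemma~\ref{lem:amp} on each window, with room to spare. Outside the gratings the Riemann invariants are transported. So $W=0$ for $|y|\ge4$ and $-1\le t\le5$, and we extend it by zero.

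\subsubsection{Transfer between stages}
Let $\Psi$ solve the adjoint equation $S\pa_t\Psi+\mA\Psi=0$ about $W^n$, with $\Psi(b)=\sqrt2\Re(e^{i\om b}\vp)$. For solutions $X$ of the homogeneous equation \eqref{eq:lin} about $W^n$, the pairing $\langle SX,\Psi\rangle$ is constant and equals $\Re z[X](b)$.

The derivative $\Phi=\pa_t\Psi$ solves \eqref{eq:lin} with $F=0$, and $\zeta(b)=\om((0,1,0)+o(1))$. Put $\mN=\|\Phi(a)\|$. By (P2), (P4), the energy estimate and Sobolev's inequality,
\begin{equation}\label{eq:Phi}
\mN\ge e^{(1-o(1))L},\qquad\|\Phi\|+\om^{-1}\|\pa_t\Phi\|+\om^{-1/2}\|\Phi\|_\infty\le C\mN\quad(0\le t\le b).
\end{equation}
Let $\Phi^+(t)$ be the trace of $\Phi^+$ at the left end of $I_n$.

We shall repeatedly use the following consequence of \eqref{eq:R} and \eqref{eq:Rlin}.
\begin{quote}
$(*)$ Suppose that the background vanishes near a point. Suppose also that the left-going characteristic through that point leaves the support of $X$, in either time direction, before it meets a grating. Then $X^-=0$ at that point.
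\end{quote}

\begin{lemma}\label{lem:leak}
There is $m_0$ supported in $a-[9,13]/\la$, with $|m_0^{(i)}|\le C_i\la^i$, such that
\[
\Big|\int m_0e^{i\om t}\Phi^+dt\Big|\ge c\,\mN L^{-1}\la^{-1/2}.
\]
\end{lemma}
\begin{proof}
In this time range $W^n=0$ on $B$, and $\Phi$ is even about $y_n$. By $(*)$, $\Phi^-=0$ at the left end of $I_n$. By the formula for $\dot z$, \eqref{eq:quasi} and \eqref{eq:bg}, we have $z[\Phi](t)=z[\Phi](a)+O(\mN/L)$. Moreover $|z[\Phi](a)|\ge c\mN$ by (P2).

Let $m$ be a nonnegative bump on $a-[10,12]/\la$, multiplied by the phase of $z[\Phi](a)$, and let $w=w[m]$. Then \eqref{eq:probe} gives $\int\langle w,\Phi\rangle_{I_n}dt\ge c\mN/\la$. By evenness, $\frac d{dt}\langle w,\Phi\rangle_{I_n}=w^+\Phi^+$, evaluated at the left end. Hence
\[
\Big|\int(t-a)\,w^+\Phi^+dt\Big|\ge c\mN/\la .
\]
By \eqref{eq:probe}, the function $\la^{1/2}L^{-1}(t-a)w^+$ has the form $\Re(m_0e^{i\om t})$, with $m_0$ as required.
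\end{proof}

Let $X^n$ solve \eqref{eq:lin} about $W$, with $F=0$ and $X^n(a_n)=\sqrt2\Re(e^{i\om_na_n}\vp)$. It lies in the cone of (P2).

\begin{lemma}\label{lem:transfer}
The parameters $a_{n+1},m_{n+1},\eta_{n+1}$ can be chosen successively, for $n=n_0,\dots,J-1$, so that
\begin{equation}\label{eq:transfer}
\big|\Re z_n[X^{n+1}](b_n)\big|\ge e^{(1-o(1))L_n}\|X^{n+1}(b_{n+1})\| .
\end{equation}
\end{lemma}
\begin{proof}
Primes refer to stage $n+1$. By Lemma~\ref{lem:bg}, later choices do not affect $X=X^{n+1}$ for $t\ge a'$. So we may work with $W^{n+1}$.

\emph{Step 1: choice of the probe.} Let $\sigma\approx2^{-n-1}$ be the distance between $I'$ and $I_n$, and put $\Theta(t)=\Phi^+(t+\sigma)$. Lemma~\ref{lem:leak} and an integration by parts give $|\int m_0e^{i\om t}\pa_t\Phi^+|\ge c\om\mN L^{-1}\la^{-1/2}$. By \eqref{eq:Phi}, $\int|m_0\pa_t\Phi^+|\le C\om\mN\la^{-1/2}$.

Take the real or the imaginary part of $m_0e^{i\om t}$, translate it by $\sigma$, and split it by a partition of unity of scale $1/\la'$. There are $\la^{o(1)}$ pieces. One of them, $m^0$, satisfies
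\begin{equation}\label{eq:piece}
\Big|\int m^0\dot\Theta\Big|\ge\om\mN\la^{-1/2-o(1)},\qquad\Big|\int m^0\dot\Theta\Big|\ge\frac cL\int|m^0\dot\Theta| .
\end{equation}
Indeed, for small $c$ the pieces that violate the second inequality contribute at most half of the total. Note that $\|\xi\hat m^0\|_{L^1}\le C\om$.

Choose $b'$ so that $m^0$ is supported in $b'+[10,12]/\la'$. Then \eqref{eq:time} holds. The amplitude $z'=z_{n+1}[X](b')$ does not depend on the probe. Put $m_{n+1}=m^0z'/|z'|$, and normalize $\|X(b')\|=1$ for $\eta'=0$. Then $|z'|\ge c$.

\emph{Step 2: first variation.} A subscript $\eta$ indicates the value of $\eta'$. Let $\mathsf x(\eta)=\Re z_n[X_\eta](b)$. From now on take $\Psi$ and $\Phi$ about $W^{n+1}_0$. This does not change them in the future of $(b',y')$. Differentiating $\langle S_\eta X_\eta,\Psi\rangle$ in time gives
\[
\mathsf x(\eta)-\mathsf x(0)=\int_{a'}^b\!\int(\gamma_\eta-\gamma_0)X_{\eta,1}\Phi_1/Z .
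\]
Put $\tau=2L'/\la=\la^{-1+o(1)}$. The common support of $X$ and $\Phi$ lies in a right-going strip of width $2\tau$ that joins the two gratings and meets no other one. Let $\Sigma$ be the part of it outside the past of $(b'+10/\la',y')$ and outside the future of $(b'+12/\la',y')$.

The integrand is supported in $\Sigma$, and $\Sigma$ meets no active box. So (P2), (P4) and localized energy estimates give, on the time slices of $\Sigma$,
\[
\|X_\eta\|\le C,\qquad\|\Phi\|\le C\mN,\qquad\|\pa_tX_0\|\le\om'^C,\qquad\|X_\eta-X_0\|\le\eta\om'^C .
\]
Let $w$ be the sideways solution of the linearized equation with the data of the probe. It equals $w[m_{n+1}]$ on $I'$. Applying \eqref{eq:S2} to $W_0^{n+1}+\eta w$, we get
\begin{equation}\label{eq:var}
\mathsf x(\eta)-\mathsf x(0)=\eta\mathcal J+O(\eta^2\om'^C\mN),\qquad\mathcal J=\iint_\Sigma G''(p)\,w_1X_{0,1}\Phi_1/Z .
\end{equation}

\emph{Step 3: the size of $w$.} By \eqref{eq:probe}, $w$ is bounded at the ends of $I'$ by $\Lambda=\om\la^{-1/2+o(1)}$, and so is the $L^1$ norm of its Fourier transform. We claim that $|w|\le C\Lambda$ on $\Sigma$ outside $I'$. Away from $I_n$, such a bound propagates by \eqref{eq:Rlin}.

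Between the gratings, the background in $\Sigma$ consists only of waves of stage $n+1$, whose gradient is at most $C\om'^{-0.01}$. Hence, up to an error $\Lambda\om'^{-0.009}$, $w$ consists there of two pulses. The left-going pulse meets $\Sigma$ only within distance $\tau$ of $I'$. The right-going pulse travels in the zero background, and it also crosses $I_n$ in that background. Its spectrum lies in $|\xi|\ge3\om$, up to tails smaller than every power of $1/\om'$. By Lemma~\ref{lem:cav}, it remains $O(\Lambda)$ in $I_n$. The error is multiplied by at most $\om^2=\om'^{0.002}$ in $I_n$. This proves the claim.

\emph{Step 4: evaluation of $\mathcal J$.} By \eqref{eq:Phi}, the region $y\in I'$ contributes $O(\om^{1/2}\mN)$. Outside $I'$, the times within $5\tau$ of $a'$ or $b$ contribute at most $C\tau\Lambda\mN=\om\mN\la^{-3/2+o(1)}$. At the remaining times only the right-going pulse matters, up to $O(\mN)$.

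On this pulse $X^-=\Phi^-=0$ by $(*)$, and $w^+,X^+,\Phi^+$ are transported unchanged. Since $G''(1)=-\frac85$, the contribution of the pulse is
\[
-\tfrac15(\sigma+O(\tau))\int w^+X^+\Theta\,dt,
\]
where $w^+$ and $X^+$ are traces at the right end of $I'$. There $X^-=0$ as well, and $X$ is even about $y'$. Therefore $\frac d{dt}\langle w,X\rangle_{I'}=-w^+X^+$, and the last integral equals $\int\langle w,X\rangle_{I'}\dot\Theta\,dt$. As in Lemma~\ref{lem:leak},
\[
\langle w,X\rangle_{I'}=m^0(t)\big(|z'|/\sqrt2+O(1/L')\big)+O(\om'^{-0.4}).
\]
Since $n^CL=o(L')$, \eqref{eq:piece} now gives $|\mathcal J|\ge\om\mN\la^{-1/2-o(1)}\ge\mN$.

Take $\eta=\om'^{-n-1}=e^{-o(L)}$. By \eqref{eq:var}, either $|\mathsf x(0)|$ or $|\mathsf x(\eta)|$ is at least $\eta\mN/4$. Choosing $\eta'$ accordingly proves \eqref{eq:transfer}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:euler}}

\paragraph{Step 1: the seed.}
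Apply Lemma~\ref{lem:leak} with $n=J$. Let $y_L$ be the left end of $I_J$, and put $g(y)=\Re(c_0m_0(t)e^{i\om_Jt})$ with $t=y_L-y$ and $|c_0|=1$. Let $X^{J+1}$ be the linearized solution with $X^{J+1}(0)=(0,g^{(k)})$, and set $b_{J+1}=0$.

The background vanishes along the right-going characteristics from the support of $g$ to $I_J$. On that support, $\Phi^-(0)=0$ by $(*)$. Therefore
\[
\Re z_J[X^{J+1}](b_J)=\int\Psi_2(0,y)g^{(k)}dy=\frac12\int\Phi^+(y_L-y)\,g^{(k-1)}(y)\,dy .
\]
Derivatives that fall on $m_0$ give terms smaller by a factor $\la_J/\om_J$. So for a suitable $c_0$, inequality \eqref{eq:transfer} holds also for $n=J$.

Define $T_n$ by $\Re z_n[X^{n+1}-T_nX^n](b_n)=0$. By \eqref{eq:transfer}, (P1) and (P2),
\begin{equation}\label{eq:T}
|T_n|\,\|X^n(b_n)\|=e^{(1+o(1))L_n}\|X^{n+1}(b_{n+1})\| .
\end{equation}
Put $\kappa=e^{-L_{n_0}}$, and choose $c_{J+1}>0$ with $c_{J+1}\|X^{n_0}(b_{n_0})\|\prod_{n=n_0}^J|T_n|=\kappa$. Let $W+D$ be the solution of \eqref{eq:E} with $D(0)=c_{J+1}X^{J+1}(0)$.

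\paragraph{Step 2: a weighted energy.}
Let $\Gamma_n$ be the future of $(b_n+20/\la_n,y_n)$ for the solution $W+D$. By convention, $\Gamma_{n_0}$ is empty and $\Gamma_{J+1}$ is the whole domain. Put $\Omega=\om_n^3$ on $\Gamma_{n+1}\setminus\Gamma_n$. In this step $\gamma$ refers to $W+D$. With $D_i=\pa_t^iD$, let
\[
E^2=\sum_{i=0}^2\|\Omega^{2-i}D_i\|_\gamma^2 .
\]
We argue by continuity while $E$ is small. The equations and Sobolev's inequality give $|D|+|\nabla D|\le CE$, and $|D|\le C\om_n^{-3}$ on $\pa\Gamma_n$. Thus $\pa\Gamma_n$ is within $C\om_n^{-3}$ of the corresponding characteristics of $W$. By Lemma~\ref{lem:bg}, $W=W^n$ on $\Gamma_{n+1}$. It follows from \eqref{eq:bg} that $D_i$ solves \eqref{eq:lin} with
\[
|F_i|\le C(1+|\gamma_t|)|D_i|+C\Omega\sum_{i'<i}|D_{i'}|,\qquad i\le2 .
\]
The weight decreases when a cone $\Gamma_n$ is entered, so its jumps have the favorable sign. Hence $\dot E\le CE$ between the windows.

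During window $n$ we have $\Omega=\om_n^3$ on $B$. The amplitudes of $\Omega D_1$ and $D_2$ are $o(E)$, by the remark following (P4). So \eqref{eq:loc} gives, on each step,
\begin{equation}\label{eq:LY}
E(t+1/\la_n)\le(1+o(1))E(t)+C\om_n^6\sup\|D\| .
\end{equation}
Finally, $D$ solves the equation linearized about $W$ with a source of norm at most $CE^2$.

\paragraph{Step 3: the relay.}
We show by descending induction that there are numbers $c_n=T_nc_{n+1}(1+O(e^{-L_n/3}))$ such that, with $s_n=|c_n|\,\|X^n(b_n)\|$,
\begin{equation}\label{eq:ind}
\|D(b_n)-c_nX^n(b_n)\|\le s_ne^{-L_{n-1}/2},\qquad E(b_n)\le\om_n^7s_n .
\end{equation}
For such numbers, \eqref{eq:T} and the choice of $c_{J+1}$ imply
\[
s_n=e^{(1+o(1))L_n}s_{n+1},\qquad s_n\le e^{-0.9L_{n-1}},\qquad\kappa/2\le s_{n_0}\le2\kappa .
\]

The case $n=J+1$ is clear. Assume \eqref{eq:ind} for $n+1$. By Step 2, the same bounds hold at time $a_n$, up to constant factors. Let $X$ be the linearized solution with $X(a_n)=D(a_n)$, and define $c_n$ by $\Re z_n[X-c_nX^n](b_n)=0$. The formula for $c_n$ follows from (P1) and \eqref{eq:transfer}. Put $\beta(t)=e^{-0.9\la_n(b_n-t)}$. By (P3) and (P2),
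\[
\|X-c_nX^n\|\le e^{o(L_n)}s_{n+1},\qquad\|X(t)\|\le Cs_n\beta(t).
\]
As long as $\|D-X\|\le s_n\beta$, inequality \eqref{eq:LY} gives $E\le\om_n^7s_n\beta$. Duhamel's formula and (P1) then give
\[
\|D-X\|\le\om_n^{15}s_n^2\beta^2\le e^{-0.8L_{n-1}}s_n\beta^2 .
\]
This closes the continuity argument and proves \eqref{eq:ind}.

Thus $E$ stays small, and $W+D$ is smooth on $[0,3]$. After $b_{n_0}$ both solutions have bounded gradients, so the backward $L^2$ estimate gives $\|D(3)\|\ge c\kappa$.

\paragraph{Step 4: proof of (E1) and (E2).}
Let $U^J_-$ and $U^J_+$ be the Eulerian forms of $W$ and $W+D$, with $x=\frac53y$ far to the left. Let $d(t)=\exp(-\la_J|[t,\infty)\cap[a_J,b_J]|)$. Step 3 and (P1) give $\|D\|\le e^{o(L_J)}d$.

The same bound follows for every time derivative, by induction on its order. Before $a_J$ we use the energy estimate, and on $[a_J,b_J]$ we use (P4). After $b_J$ we use the usual tame estimate, whose growth factor is $\exp(C\sum_{n<J}L_n)=e^{o(L_J)}$. In each case the coefficients of the lower-order terms are $e^{o(L_J)}$, by Lemma~\ref{lem:bg}. The equations give the $y$-derivatives. Particle positions differ by the time integral of the difference of the velocities. Hence $U^J_+-U^J_-\in d\mO$. For $t\le b_J$, this difference is at most $\om_J^Cs_J\to0$.

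Take for $K$ the convex hull of the support of the seed, and $\mathcal Z=\{y\le0,\ t-y\le a_J-y_J\}$. This proves (E2).

The bounds in (E1) follow from Lemma~\ref{lem:bg} and Step 2, if $n_0$ is large. The media converge uniformly, because $h_n\to\infty$. Also $|\nabla W^n|\le C\la_n$, $|W-W^n|\le\om_{n+1}^{-1/2}$ and $|\nabla D|\le1$. This gives equicontinuity. In any limit, the Lagrangian fields differ at $t=3$ by at least $c\kappa$ in $L^2$. The Eulerian fields at a given time determine the Lagrangian ones, so they differ too.

\paragraph{Step 5: proof of (E3).}
For a linearized solution $\dot U$, put $\xi=-\rho^{-1}\int_{-\infty}^x\dot\rho$. Then $\dot U+\xi\pa_xU$ solves the linearized Lagrangian equations. Conversely, $\xi$ is recovered by integrating the variation of $1/\rho$ with respect to mass. These transformations preserve our classes. The variation of the entropy is a time integral of the sources. What remains is \eqref{eq:lin} with a source in the given class.

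About $U_+^J$, we solve forward in time and estimate as in Step 4, using (P1) and Duhamel's formula on $[a_J,b_J]$.

About $U^J_-$, we integrate the entropy from the left end of the time interval. We cut off $\gamma-1$ and the source in time, outside a neighborhood of $[0,3]$. Then we solve \emph{sideways} from zero data on $y=0$. The growth factor is $Ce^{\int|q|}\le\om_J^2=e^{o(L_J)}$, and the same argument bounds all derivatives. The solution vanishes on $\mathcal Z$, since this set contains the sideways domain of dependence of each of its points. For large $|y|$ the solution is a free wave with compactly supported data. So it has bounded support in $y$ for $t$ near $[0,3]$. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Fix $k\ge2$ and $N\ge2k+3$. Put $L=L_J$, $\ep=e^{-L/N}$ and $M_\pm=M_{U^J_\pm}$, and let $J\to\infty$. Then $e^{o(L)}=\ep^{-o(1)}$. We write $\mR[F]=\mD F-\ep^{-1}Q[F,F]$.

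We extend the classes $\mO$ and $d\mO$ to functions of $(t,x,v)$ that are symmetric about the $v_1$-axis. The bounds are required with an extra factor $M_\pm^\alpha$, for every $\alpha<1$. For differences, the class $d\mO$ is a condition only on $\{d<1\}$, where by (E2) both signs give the same class. The \emph{layer class} $\mB$ consists of functions supported in $[0,1/\la_J]\times K$ with
\[
|(\ep\pa_t)^i\pa_x^{i'}\ell|\le\ep^{N-o(1)}e^{-ct/\ep}\mu^\alpha\qquad\text{for all }i,i'\text{ and }\alpha<1,
\]
where $c>0$ may depend on the indices.

\subsubsection{A kinetic seed with no low moments}
Let $\mathcal H_l$ be the space of functions $\psi(|v|)P_l(v_1/|v|)$. The operator $\mL=\mL_\mu$ preserves $\mathcal H_l$ and is invertible on it for $l\ge2$. Multiplication by $v_1$ maps $\mathcal H_l$ into $\mathcal H_{l-1}\oplus\mathcal H_{l+1}$, and its component $v_1^\uparrow$ into $\mathcal H_{l+1}$ is injective. Thus $\psi^*=(\mL^{-1}v_1^\uparrow)^k(v_1\mu)$ is a nonzero element of $\mathcal H_{k+1}$. Choose $\psi\in\mathcal H_{k+1}\cap C_c^\infty$ with $\langle\psi,\psi^*\rangle_\mu\ne0$.

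Let $\ell_0(\tau)=e^{\tau\mL}\psi$, and solve $\pa_\tau\ell_i=\mL\ell_i-v_1\ell_{i-1}$ for $1\le i\le k$. For $i<k$ take $\ell_i(0)=0$. Then $\ell_i$ contains only degrees $l\ge k+1-i\ge2$, so it decays exponentially by (K3).

The function $\ell_k$ also decays if $\ell_k(0)$ is the projection of $\int_0^\infty v_1\ell_{k-1}d\tau$ onto $\ker\mL$. This projection has the form $c_1v_1\mu$. Since $\int_0^\infty\ell_{k-1}d\tau=-(\mL^{-1}v_1)^{k-1}\mL^{-1}\psi$, the constant $c_1$ is a nonzero multiple of $\langle\psi,\psi^*\rangle_\mu$. With $H$ from (E2), put $H_0=-3H/(5c_1)$ and
\begin{equation}\label{eq:layer}
\ell=\sum_{i=0}^k\ep^{i-k}H_0^{(i)}(x)\,\ell_i(t/\ep).
\end{equation}
All layers are cut off smoothly near $t=1/\la_J$. The resulting errors lie in $\ep^j\mB$ for every $j$.

\begin{lemma}\label{lem:hilbert}
For every $j\ge0$ there are $F_\pm\in M_\pm+\ep\mO$ and $\ell\in\ep^{-k}\mB$ such that:
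\begin{enumerate}[label=(\alph*)]
\item $\mR[F_\pm]\in\ep^j\mO$ is microscopic, and $F_-=\mu$ on $\mathcal Z$;
\item $(F_+-M_+)-(F_--M_-)\in\ep d\mO$ and $\mR[F_+]-\mR[F_-]\in\ep^jd\mO$, and $F_+=F_-$ outside the future of $\{0\}\times K$;
\item $\mR[F_++\ell]-\mR[F_+]\in\ep^j\mB$;
\item $(F_++\ell-F_-)(0)-\ep^{-k}H_0\psi$ is the initial value of an element of $\ep^{j+1}\mB$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $j=0$ take $F_\pm=M_\pm$ and the layer \eqref{eq:layer}. Then $\mD\ell-\ep^{-1}\mL\ell=H_0^{(k+1)}v_1\ell_k\in\mB$. The quadratic terms lie in $\ep^{N-2k-1}\mB\subset\mB$. At $t=0$, the difference $M_+-M_-$ equals $\frac35H^{(k)}v_1\mu$ up to a quadratic error, and this cancels $H_0^{(k)}\ell_k(0)$. We pass from $j$ to $j+1$ by three corrections.

First, add $\ep\mL_{M_\pm}^{-1}\mR[F_\pm]$ to $F_\pm$. By (K3), this correction lies in $\ep^{j+1}\mO$. Its derivatives and differences are handled by differentiating or subtracting the defining equations. The new residuals lie in $\ep^{j+1}\mO$ and have zero mass.

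Second, let $\varrho\in\ep^j\mB$ be the function in (c). Add to $\ell$ the decaying solution of $\ep\pa_t\ell'-\mL\ell'=-\ep\varrho$ whose microscopic part at $t=0$ cancels that of the error in (d). Decay determines the remaining part of $\ell'(0)$, and $\ell'\in\ep^{j+1}\mB$ by (K3). On the support of the layers, $F_+-\mu$ has size $\ep^{N-o(1)}$. So (c) now holds for $j+1$, and the error in (d) lies in $\ker\mL$.

Third, add to $F_\pm$ the elements of $\ker\mL_{M_\pm}$ that cancel the momentum and the energy of the residuals. They solve linearized Euler equations. For the minus sign, use the first part of (E3). For the plus sign, take the same initial moments minus those of the error in (d), and apply the second part of (E3) to the difference. The corrections lie in $\ep^{j+1}\mO$, and their difference lies in $\ep^{j+1}d\mO$. The residuals become microscopic and remain in $\ep^{j+1}\mO$. Since $M_+(0)-\mu$ has size $\ep^{N-o(1)}$ on $K$, the error in (d) gains a factor $\ep$.
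\end{proof}

\subsubsection{The remainder}
The usual energy estimate grows at the rate $\|\pa_x\theta\|_\infty$, which is far too large here. The next lemma avoids this rate.

\begin{lemma}\label{lem:rem}
There is an absolute constant $C_0$ with the following property. Let $j\ge3C_0N$, and let $F$ be $F_-$ or $F_++\ell$ from Lemma~\ref{lem:hilbert}. If $f_0\ge0$ and $\|f_0-F(0)\|_{\mX}\le\ep^j$, then for large $J$, equation \eqref{eq:B} has a nonnegative solution on $[0,3]$ with data $f_0$ and $\sup_t\|f-F\|_{\mX}\le\ep^{j-C_0N}$.
\end{lemma}
\begin{proof}
Write $F=M+\ep F_1$, with $M$ the corresponding Euler Maxwellian. The letter $\mathsf B$ denotes quantities of size $\ep^{-o(1)}$. Double bars denote the $L^2_x$ norms of the velocity norms. Consider the linear problem
\[
\mD g-\ep^{-1}\mL_Mg=2Q[F_1,g]+\mathsf s,\qquad\varsigma(t)=\|\langle v\rangle^{-1/2}\mathsf s\|_{\mu_0}.
\]
We have $\mL_M=\mL_{\mu_0}+2Q[M-\mu_0,\cdot]$, where $M-\mu_0$ is small. The conserved moments of $g$ are bounded by $C|g|_M$. So (K1) and (K2) give
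\begin{equation}\label{eq:glob}
\frac d{dt}\|g\|_{\mu_0}^2+\frac c\ep\|g\|_{\mu_0,1}^2\le\frac C\ep\|g\|_M^2+C\varsigma^2 .
\end{equation}

To estimate $\|g\|_M$, define $\xi$ by $\pa_t(\rho\xi)=\int v_1g\,dv$ and $\xi(0)=0$. Put $\tilde g=g+\xi\pa_xM$. Let $\mathsf c$ be the peculiar velocity and $s=|\mathsf c|^2/(2\theta)$. Split $\tilde g=\tilde g^0+g^\perp$, where $g^\perp$ is microscopic and
\[
\tilde g^0=M\big(\rho'+u'\cdot\mathsf c/\theta+\theta'(s-\tfrac32)\big).
\]
The mass balance reads $\int g\,dv=-\pa_x(\rho\xi)+\mathsf m$, where $\mathsf m=\int g(0)\,dv+\int_0^t\!\int\mathsf s\,dv\,dt$. Together with the definition of $\xi$, it implies $\mD\xi=u_1'-\mathsf c_1\rho'+v_1\mathsf m/\rho$. Moreover,
\[
\mD\tilde g-\ep^{-1}\mL_M\tilde g=(\mD\xi)\pa_xM+\xi\,\pa_x\mD M+2Q[F_1,g]+\mathsf s .
\]
The second and third terms on the right are microscopic, the second because $M$ solves the Euler equations.

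Multiply by $\theta\tilde g/M$ and integrate. The terms quadratic in $\tilde g^0$ are
\[
\int\Big(\tfrac12\mD(\theta/M)(\tilde g^0)^2+\theta(u_1'-\mathsf c_1\rho')(\pa_x\log M)\tilde g^0\Big)dv .
\]
By the Euler equations, this expression is linear in $(\theta_x,p_x,u_x)$. When $p_x=u_x=0$, we have
\[
\pa_x\log M=(s-\tfrac52)\theta_x/\theta,\qquad\mD(\theta/M)=\theta_x\mathsf c_1(\tfrac72-s)/M .
\]
The two integrals then equal $\rho\theta_xu_1'(\rho'-\frac32\theta')$ and $\rho\theta_xu_1'(\frac32\theta'-\rho')$, and they cancel. Hence the expression is at most $C(|p_x|+|u_x|)|\tilde g^0|_M^2$.

The mixed terms are at most $\mathsf B(\|\tilde g^0\|_M+\|\xi\|_2)\|g^\perp\|_{M,1}$. They are absorbed by the dissipation $c\ep^{-1}\|g^\perp\|_{M,1}^2$, since $\ep\mathsf B^2\to0$. The terms quadratic in $g^\perp$ are at most $\mathsf B\iint\langle v\rangle^3(g^\perp)^2/M$. The region $|v|\le\ep^{-1/4}$ is again absorbed. The rest is at most $e^{-c/\sqrt\ep}\|g\|^2_{\mu_0}$, because $\mu_0$ is colder than $M$.

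Finally, $(\pa_t+u\pa_x)\xi=u_1'+u\mathsf m/\rho$. Thus $\mathcal E=\iint\theta\tilde g^2/M+\int\rho\xi^2$ satisfies $\|g\|_M^2\le\mathsf B\mathcal E$ and
\[
\dot{\mathcal E}\le C\big(1+\|\pa_x(p,u)\|_\infty\big)\mathcal E+\mathsf B(\varsigma^2+\|\mathsf m\|_2^2)+e^{-c/\sqrt\ep}\|g\|_{\mu_0}^2 .
\]
By (E1), the Gronwall factor is at most $e^{CL}=\ep^{-CN}$. Combining this with \eqref{eq:glob}, we obtain
\[
\sup_t\|g\|_{\mu_0}^2+\int_0^3\|g\|^2_{\mu_0,1}dt\le\ep^{-CN}\Big(\|g(0)\|_{\mu_0}^2+\int_0^3\varsigma^2dt\Big).
\]

The derivative $\pa_xg$ solves the same equation with source $\pa_x\mathsf s+2\ep^{-1}Q[\pa_xF,g]$. So the estimate also holds with $H^1_x$ in place of $L^2_x$, for a larger $C$. The remainder $g=f-F$ corresponds to $\mathsf s=\ep^{-1}Q[g,g]-\mR[F]$. By (K2) and the algebra property of $H^1(\bbR)$, the contraction principle gives the solution and the stated bound.

For positivity, let $f^-$ be the negative part of $f$. Conservation of $\langle v\rangle^2$ in collisions gives
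\[
\frac d{dt}\iint\langle v\rangle^2f^-\le C\Big(\sup_x\int\langle v\rangle^3|f|\,dv\Big)\iint\langle v\rangle^2f^- .
\]
Hence $f^-=0$.
\end{proof}

\subsubsection{Completion of the proof}
Apply Lemma~\ref{lem:hilbert} with $j\ge(3C_0+1)N$, and take
\[
f_-(0)=\max(F_-(0),0),\qquad f_+(0)=f_-(0)+\ep^{-k}H_0\psi .
\]
For each $\alpha<1$ and large $J$, the function $F_-(0)$ is negative only where $M_-^{1-\alpha}\le\ep^{1/2}$. Its negative part is therefore smaller in $\mX$ than every power of $\ep$. On $K$ we have $f_-(0)=\mu$. Since $\psi$ has compact support, $f_+(0)\ge0$ as well.

By (d), Lemma~\ref{lem:rem} applies to both data. Together with (b) and (E2), it gives solutions with
\[
\sup_{t\le3}\|f_\pm-M_\pm\|_{\mX}\le\ep^{1-o(1)},\qquad\sup_{t\le1}\|f_+-f_-\|_{\mX}\le\ep^{N-k-1}.
\]
Now let $k\to\infty$ with $N=2k+3$, and choose $J$ sufficiently large for each $k$. This gives (ii), (iii) and (iv), with degree $l=k+1$.

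By (E1), a subsequence of the Euler solutions converges uniformly to a pair $U_\pm$ with $U_+(3)\ne U_-(3)$. Uniform limits of smooth solutions satisfy the conservation laws and the entropy identity. By (E2), the two limits agree for $t\le1$. This gives (i) and completes the proof. \qed

\section{Conclusions}\label{sec:concl}
This work shows that a high order of accuracy cannot make a moment model valid for all flows in the continuum regime. By Theorem~\ref{thm:main}, information that is absent from any given finite set of moments, and from every order of the Knudsen expansion, can decide the hydrodynamic limit of a hard-sphere gas. A convergence theorem for reduced models must therefore assume more than smallness, continuity and a vanishing local Knudsen number.

Two questions are not settled here. One is whether the limit can fail to exist for a single initial datum independent of the Knudsen number. The other is whether the same loss of determinism can develop from uniformly smooth data after a singularity has formed.

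\begin{thebibliography}{99}\small
\bibitem{Alinhac} S. Alinhac, Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels, Comm. PDE 14 (1989).
\bibitem{Bobylev} A. V. Bobylev, The Chapman--Enskog and Grad methods for solving the Boltzmann equation, Sov. Phys. Dokl. 27 (1982).
\bibitem{Caflisch} R. E. Caflisch, The fluid dynamic limit of the nonlinear Boltzmann equation, Comm. Pure Appl. Math. 33 (1980).
\bibitem{CLLW} Z. Cai, R. Li, Y. Lu and Y. Wang, A framework of model reduction with arbitrary orders of accuracy for the Boltzmann equation, arXiv:2505.11184.
\bibitem{CDK} E. Chiodaroli, C. De Lellis and O. Kreml, Global ill-posedness of the isentropic system of gas dynamics, Comm. Pure Appl. Math. 68 (2015).
\bibitem{CKK} M. Choe, M.-J. Kang and C. Kim, Hydrodynamic limit of the Boltzmann equation toward generic Riemann solutions with shocks, arXiv:2605.24392.
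\bibitem{Choi} H. Choi, Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity, arXiv:2610.37653.
\bibitem{Coiculescu} M. P. Coiculescu, Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Part II, arXiv:2611.10211.
\bibitem{CJS} F. Colombini, E. Jannelli and S. Spagnolo, Non-uniqueness in hyperbolic Cauchy problems, Ann. of Math. 126 (1987).
\bibitem{CFKS} H. Cycon, R. Froese, W. Kirsch and B. Simon, \emph{Schr\"odinger Operators}, Springer, 1987.
\bibitem{GPS} F. Golse, B. Perthame and C. Sulem, On a boundary layer problem for the nonlinear Boltzmann equation, Arch. Ration. Mech. Anal. 103 (1988).
\bibitem{Grad49} H. Grad, On the kinetic theory of rarefied gases, Comm. Pure Appl. Math. 2 (1949).
\bibitem{Grad63} H. Grad, Asymptotic theory of the Boltzmann equation, Phys. Fluids 6 (1963).
\bibitem{Guo} Y. Guo, Decay and continuity of the Boltzmann equation in bounded domains, Arch. Ration. Mech. Anal. 197 (2010).
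\bibitem{GJJ} Y. Guo, J. Jang and N. Jiang, Acoustic limit for the Boltzmann equation in optimal scaling, Comm. Pure Appl. Math. 63 (2010).
\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song and W. Zhang, Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity, arXiv:2610.40553.
\bibitem{JMR} J.-L. Joly, G. M\'etivier and J. Rauch, A nonlinear instability for $3\times3$ systems of conservation laws, Comm. Math. Phys. 162 (1994).
\bibitem{KLS} A. Kiselev, Y. Last and B. Simon, Modified Pr\"ufer and EFGP transforms and the spectral analysis of one-dimensional Schr\"odinger operators, Comm. Math. Phys. 194 (1998).
\bibitem{Levermore} C. D. Levermore, Moment closure hierarchies for kinetic theories, J. Stat. Phys. 83 (1996).
\bibitem{LYY} T.-P. Liu, T. Yang and S.-H. Yu, Energy method for Boltzmann equation, Physica D 188 (2004).
\bibitem{Lorenz} E. N. Lorenz, The predictability of a flow which possesses many scales of motion, Tellus 21 (1969).
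\bibitem{MR} A. Majda and R. Rosales, Resonantly interacting weakly nonlinear hyperbolic waves I, Stud. Appl. Math. 71 (1984).
\bibitem{vNW} J. von Neumann and E. Wigner, \"Uber merkw\"urdige diskrete Eigenwerte, Phys. Z. 30 (1929).
\bibitem{Nishida} T. Nishida, Fluid dynamical limit of the nonlinear Boltzmann equation to the level of the compressible Euler equation, Comm. Math. Phys. 61 (1978).
\bibitem{OpenAI} OpenAI, Nonuniqueness for the periodic hard-sphere Boltzmann equation, preprint (2026), github.com/openai/math.
\bibitem{Ruelle} D. Ruelle, Microscopic fluctuations and turbulence, Phys. Lett. A 72 (1979).
\bibitem{ST} H. Struchtrup and M. Torrilhon, Regularization of Grad's 13 moment equations, Phys. Fluids 15 (2003).
\bibitem{TY} B. Temple and R. Young, The nonlinear theory of sound, arXiv:2305.15623.
\bibitem{Yu} S.-H. Yu, Hydrodynamic limits with shock waves of the Boltzmann equation, Comm. Pure Appl. Math. 58 (2005).
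\end{thebibliography}
\end{document}
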